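\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\oo}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}

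\begin{document}

\title[K-polystable log Fano pairs in positive characteristic]
{Automorphisms of K-polystable log Fano pairs in~positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the Cartier operator and the valuative definition of K-stability, we prove Matsushima's theorem in positive characteristic: the reduced automorphism group of a K-polystable log Fano pair is reductive. We also prove that K-polystable degenerations are unique. There are no restrictions on the dimension or on the characteristic.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A theorem of Matsushima \cite{Ma57} says that a Fano manifold with a K\"ahler--Einstein metric has a reductive automorphism group. The algebraic counterpart of the existence of such a metric is K-polystability. In characteristic $0$, it was shown in \cite{BX19} that K-polystable degenerations of log Fano pairs are unique, and that K-stable pairs have finitely many automorphisms. In \cite{ABHX20}, the automorphism group of any K-polystable log Fano pair was proven to be reductive. These results are among the main steps in the construction of K-moduli spaces.

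In this paper, we consider the same questions in characteristic $p>0$. The proofs in \cite{BX19, ABHX20} depend on inversion of adjunction and on the minimal model program, which are not available there in arbitrary dimension. The problem of extending the theory to positive characteristic is raised in \cite[Section 2]{XZ26}, where the lack of resolutions and of the minimal model program is named as the main obstacle.

In characteristic $0$, K-stability is detected by the invariants $\beta(v)=A(v)-S(v)$ of real valuations, see \cite{Li17, Fu19, BJ20, LXZ22}. We take this criterion as the definition, with the log discrepancy $A(v)$ in characteristic $p$ defined as in \cite{Ca20}. Thus, a pair is K-polystable if $\beta(v)\geq 0$ for all $v$, and equality holds only for valuations induced by torus actions, see Definition \ref{def-k}. Our main result is as follows.

\begin{theorem}
\label{main-thm}
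Let $(X,\Delta)$ be a log Fano pair over an algebraically closed field of characteristic $p>0$. Consider $\Aut(X,\Delta)$ with its reduced structure.
\begin{enumerate}
\item If $(X,\Delta)$ is K-stable, then $\Aut(X,\Delta)$ is finite.
\item If $(X,\Delta)$ is K-polystable, then $\Aut(X,\Delta)$ is reductive.
\end{enumerate}
\end{theorem}

We do not assume that the pair is Frobenius split, or liftable to characteristic~$0$, or that $p$ is prime to the Cartier index of $K_X+\Delta$. Theorem \ref{main-thm} is obtained by comparing two degenerations of one pair. This comparison also gives the following theorem. For the notion of a family, see section \ref{sec-two}.

\begin{theorem}
\label{main-thm2}
Let $0\in C$ be a smooth pointed curve over an algebraically closed field of characteristic $p>0$. Consider two families of log Fano pairs over $\oo_{C,0}$ with special fibers $(X,\Delta)$ and $(X',\Delta')$, and an isomorphism of their generic fibers.
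\begin{enumerate}
\item If $(X,\Delta)$ is K-stable and $(X',\Delta')$ is K-semistable, then it extends to an isomorphism of the families.
\item If $(X,\Delta)$ and $(X',\Delta')$ are K-polystable, then $(X,\Delta)\simeq (X',\Delta')$.
\end{enumerate}
\end{theorem}

Let us state the limits of these results. Our hypotheses involve all real valuations. In dimension at least $4$, where resolution of singularities is open, we do not show that it is enough to test prime divisors, cf. Remark \ref{rem-divisors}. We also make no claims about the non-reduced structure of the automorphism group scheme, or about mixed characteristic.

We follow the outline of \cite{BX19} and \cite{ABHX20}. Two degenerations give filtrations on the section rings of the special fibers, and one has to glue the corresponding test configurations into a family over a surface. What is different is the way we control these filtrations. They are compatible with the Cartier operator, by an argument in the spirit of $F$-adjunction \cite{Sch09}. We show that a compatible filtration is dominated by a compatible valuation, see Proposition \ref{prop-valuation}. This takes the place of inversion of adjunction. In the K-polystable case, the Cartier operator also turns the asymptotic equality of the filtration and the valuation into an exact one, see Propositions \ref{prop-rigid} and \ref{prop-exact}. This takes the place of finite generation.

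The structure of the paper is as follows. In section \ref{sec-prelim} we collect the facts on the Cartier operator that we need. In section \ref{sec-k} we define K-stability. In section \ref{sec-compatible} we construct valuations from compatible filtrations. In section \ref{sec-torus} we study compatible filtrations that are close to a torus action. In section \ref{sec-two} we compare two degenerations. Theorems \ref{main-thm} and \ref{main-thm2} are proven in section \ref{sec-proof}.

\section{Preliminaries}
\label{sec-prelim}

The ground field $k$ is algebraically closed of characteristic $p>0$. The letter $q$ always denotes a power $p^e$.

\begin{definition}
A \emph{log Fano pair} is a klt pair $(X,\Delta)$, where $X$ is a normal projective variety of dimension $n\geq 1$ and $\Delta$ is an effective $\mathbb{Q}$-divisor, such that $-K_X-\Delta$ is ample.
\end{definition}

\subsection{Cartier operator}
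We refer to \cite[1.3]{BK05} for the following facts. Let $Y$ be a normal variety of dimension $n$. Let $x_1,\ldots,x_n$ be a separating transcendence basis of $k(Y)$, and put $\omega_0=\frac{dx_1}{x_1}\wedge\ldots\wedge\frac{dx_n}{x_n}$. Any $f\in k(Y)$ has a unique expansion $f=\sum g_\alpha^p x^\alpha$ with $0\leq \alpha_i<p$. The \emph{Cartier operator} on rational $n$-forms is given by $\mathcal{C}(f\omega_0)=g_0\omega_0$. It does not depend on the choice of the $x_i$.

For a rational $n$-form $\omega\neq 0$, define an additive surjective map $\tau_\omega\colon k(Y)\to k(Y)$ by $\mathcal{C}(f\omega)=\tau_\omega(f)\omega$. Then
\begin{equation}
\label{eq-tau}
\tau_\omega(g^pf)=g\,\tau_\omega(f),\qquad \tau_{g\omega}(f)=\tau_\omega(g^{1-p}f).
\end{equation}
Put $K_Y=\dv\omega$, and let $\mathrm{Fr}$ be the Frobenius morphism. For any Weil divisor $D$, duality gives
\begin{equation}
\label{eq-duality}
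\operatorname{Hom}\big(\mathrm{Fr}^e_*\oo_Y(D),\oo_Y\big)=\big\{f\mapsto \tau_\omega^e(yf)\ \big|\ \dv y\geq (q-1)K_Y+D\big\}.
\end{equation}

\begin{lemma}
\label{lem-residue}
Assume that $\omega$ has a simple pole along a prime divisor $E\subset Y$, and let $\bar\omega$ be its residue. Then $\ord_E\tau_\omega(f)\geq \ord_E(f)/p$, with equality for some $f\neq 0$. If $\ord_E f\geq 0$, then $\tau_\omega(f)|_E=\tau_{\bar\omega}(f|_E)$.
\end{lemma}
\begin{proof}
Let $x_1$ be a uniformiser for $E$, and let $x_2,\ldots,x_n$ restrict to a separating transcendence basis of $k(E)$. Then $\omega_0$ has a simple pole along $E$, and
\[
\ord_E\Big(\sum g_\alpha^px^\alpha\Big)=\min_\alpha\big(p\ord_E g_\alpha+\alpha_1\big).
\]
This gives all the claims for $\omega_0$. Since $\omega/\omega_0$ is a unit along $E$, the general case follows from \eqref{eq-tau}.
\end{proof}

\subsection{Section ring}
\label{subsec-ring}
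Let $(X,\Delta)$ be a log Fano pair. Fix a rational $n$-form $\omega\neq 0$, and put $K_X=\dv\omega$. Choose $N\geq 1$ such that $L=-N(K_X+\Delta)$ is a very ample Cartier divisor and the normal domain
\[
R=\bigoplus_{m\geq 0}R_m,\qquad R_m=\{f\in k(X)\mid \dv f+mL\geq 0\},
\]
is generated by $R_1$. Choose $r>0$ such that the set $\QQ$ of those $q>r$ for which $j_q=(q-1-r)/N$ is an integer is infinite, and such that the space
\[
W=\{h\in k(X)\mid \dv h\geq r(K_X+\Delta)\}
\]
is non-zero. Any large $r$ in a suitable residue class modulo $N$ has these properties.

For $h\in W$ and $q\in\QQ$ we have $\dv h\geq (q-1)K_X+j_qL$. So by \eqref{eq-duality} we get maps
\begin{equation}
\label{eq-phi}
\varphi_{q,h}\colon R_{qm+j_q}\to R_m,\qquad f\mapsto\tau_\omega^e(hf).
\end{equation}
We extend them by zero in the other degrees to an additive map $\varphi_{q,h}\colon R\to R$. It satisfies $\varphi_{q,h}(g^qf)=g\,\varphi_{q,h}(f)$.

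If we identify $f\in R_m$ with $f\omega^{-mN}$ and $h\in W$ with $h\omega^{-r}$, then by \eqref{eq-tau} the maps \eqref{eq-phi} do not depend on $\omega$. Hence $\Aut(X,\Delta)$ acts on $R$ and on $W$, and the map $(h,f)\mapsto\varphi_{q,h}(f)$ is equivariant.

The next lemma is a variant of the construction of test elements in \cite{HH90}.

\begin{lemma}
\label{lem-test}
There exist $\epsilon_0>0$ and a homogeneous element $0\neq a\in R$ with the following property. For all large $q\in\QQ$, all $0\neq h\in W$, and all homogeneous $0\neq g\in R$ with $\deg g\leq\epsilon_0q$, we have $a\in\varphi_{q,h}(gR)$.
\end{lemma}
\begin{proof}
Let $P\subset R$ be the polynomial ring generated by $n+1$ general elements of $R_1$. This extension is finite and generically separable. Denote its degree by $\kappa$. By \cite[6.4, 6.5]{HH90}, there is a homogeneous $0\neq d\in P$ such that for all $q$ we have
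\[
d\cdot R^{1/q}\subset R[P^{1/q}]\simeq R\otimes_PP^{1/q}.
\]
Let $g_1\neq 0$ be homogeneous with $\kappa\deg g_1<q$. Its norm has the form $g_1g_2\in P$ with $g_2\in R$, and has degree less than $q$. So $(g_1g_2)^{1/q}$ is a non-zero $k$-linear combination of the monomials that form the standard basis of $P^{1/q}$ over $P$. Take a $P$-linear map $\pi\colon P^{1/q}\to P$ that sends it to $1$, and put
\[
\theta(f)=(1\otimes\pi)\big(d\cdot(g_2f)^{1/q}\big).
\]
Then $\theta$ is an $R$-linear map $\mathrm{Fr}^e_*R\to R$ with $\theta(g_1)=d$. Passing to a homogeneous component, we may assume that $\theta(R_{qm+i})\subset R_m$ for all $m$, where $i=\deg g_1-q\deg d$. By \eqref{eq-duality}, there is $y\in k(X)$ such that
\[
\tau_\omega^e(yg_1)=d,\qquad \dv y\geq (q-1)K_X+iL.
\]

Fix $l\gg 0$, a function $h'\neq 0$ with $\dv h'\geq (lN-r)(K_X+\Delta)$, and $0\neq a_0\in R_l$ with $\dv a_0+lL\geq\Delta$. Then $hh'\in R_l$. Put $\epsilon_0=1/(2\kappa)$. For large $q$ we can apply the above to $g_1=g\cdot hh'$. The function $f=yh'a_0^q$ satisfies
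\[
\dv f\geq (q-1-r+lN)(K_X+\Delta)+(i-ql)L=-\big(q(\deg d+l)+j_q-\deg g\big)L.
\]
So $f$ is an element of $R$ of degree $q(\deg d+l)+j_q-\deg g$, and $\varphi_{q,h}(gf)=a_0d$. We put $a=a_0d$.
\end{proof}

\section{K-stability}
\label{sec-k}

By a valuation we mean a real valuation of a function field that is trivial on $k$. For a valuation $v$ and a non-zero rational form $\omega$ of top degree, put
\[
A_\omega(v)=\frac{1}{p-1}\sup\{v(f)\mid\tau_\omega(f)=1\}\in\mathbb{R}\cup\{\infty\}.
\]
By \eqref{eq-tau} we have $A_{g\omega}(v)=A_\omega(v)+v(g)$. By Lemma \ref{lem-residue}, for a prime divisor $E$ on a normal model we have
\begin{equation}
\label{eq-divisorial}
A_\omega(\ord_E)=1+\ord_E\omega.
\end{equation}

\begin{definition}[{cf. \cite{Ca20}}]
The \emph{log discrepancy} of a valuation $v$ of $k(X)$ is $A_{(X,\Delta)}(v)=A_\omega(v)-v(K_X+\Delta)$, where $K_X=\dv\omega$.
\end{definition}

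This number does not depend on $\omega$. By \eqref{eq-divisorial}, it is the usual log discrepancy when $v=\ord_E$.

\begin{lemma}
\label{lem-iterate}
We have $\sup\{v(f)-q\,v(\tau_\omega^ef)\mid\tau_\omega^ef\neq 0\}=(q-1)A_\omega(v)$.
\end{lemma}
\begin{proof}
Denote the supremum by $\alpha_e$. By \eqref{eq-tau}, for any fixed $g\neq 0$ the supremum of $v(f)-p\,v(g)$ over all $f$ with $\tau_\omega f=g$ equals $(p-1)A_\omega(v)$. Hence $\alpha_1=(p-1)A_\omega(v)$ and $\alpha_{e+1}=\alpha_1+p\alpha_e$.
\end{proof}

A \emph{semifiltration} on $R$ is a collection of functions $F\colon R_m\to\mathbb{R}\cup\{\infty\}$ such that $F(0)=\infty$, $F=0$ on $k^*\subset R_0$, and
\[
F(f+g)\geq\min\{F(f),F(g)\},\qquad F(fg)\geq F(f)+F(g),
\]
where in the first inequality $f$ and $g$ have the same degree. It is \emph{multiplicative} if the second inequality is always an equality. It is a \emph{filtration} if $F(f)<\infty$ for $f\neq 0$. A filtration is \emph{linearly bounded} if $|F|\leq C_0m$ on $R_m\setminus\{0\}$ for some constant $C_0$.

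For a filtration $F$, a basis $f_i$ of $R_m$ is \emph{adapted} if $F(\sum c_if_i)=\min_{c_i\neq 0}F(f_i)$. Any two filtrations have a common adapted basis. Using an adapted basis, put
\[
S_m(F)=\frac{\sum_i F(f_i)}{mN\dim R_m},\qquad S(F)=\lim_{m\to\infty}S_m(F).
\]
The limit exists and is finite if $F$ is linearly bounded \cite{BC11}, and it is $+\infty$ otherwise.

Since $R_m\subset k(X)$, a valuation $v$ gives a multiplicative filtration, which we denote by the same letter. Conversely, a multiplicative filtration $\nu$ defines a valuation by $v(f/g)=\nu(f)-\nu(g)$ for $f,g\in R_m$. Then for some $c\in\mathbb{R}$ we have
\begin{equation}
\label{eq-nu}
\nu(f)=v(f)+cm\quad\text{for } f\in R_m,\qquad S(\nu)=S(v)+c/N.
\end{equation}
The expected vanishing order of $-K_X-\Delta$ along $v$ is $S_{(X,\Delta)}(v)=S(v)-v(K_X+\Delta)$. For a valuation with finite log discrepancy, we put
\[
\beta_{(X,\Delta)}(v)=A_{(X,\Delta)}(v)-S_{(X,\Delta)}(v)=A_\omega(v)-S(v).
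\]

Let $\mathbb{T}\subset\Aut(X,\Delta)$ be a torus, and let $\xi$ be a real linear function on its character lattice. Sending $f=\sum f_\chi$ to $\min\{\xi(\chi)\mid f_\chi\neq 0\}$, we get a multiplicative filtration on $R$. We say that the corresponding valuation is of \emph{product type}. The trivial valuation is of product type.

\begin{definition}[{cf. \cite{Li17, Fu19, BJ20, LXZ22}}]
\label{def-k}
A log Fano pair $(X,\Delta)$ is
\begin{enumerate}
\item \emph{K-semistable}, if $\beta_{(X,\Delta)}(v)\geq 0$ for any valuation $v$ with finite log discrepancy,
\item \emph{K-polystable}, if moreover equality holds only for valuations of product type,
\item \emph{K-stable}, if it is K-semistable and equality holds only for the trivial valuation.
\end{enumerate}
\end{definition}

\begin{remark}
\label{rem-divisors}
Assume that log resolutions exist, as they do in dimension at most $3$. Then by \cite{Ca20} the above log discrepancy agrees with the one defined in \cite{JM12}. In this case, approximation by monomial valuations shows that an inequality $A_{(X,\Delta)}\geq\delta\, S_{(X,\Delta)}$ holds for all valuations once it holds for all prime divisors over $X$. We do not use this fact.
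\end{remark}

\section{Compatible filtrations}
\label{sec-compatible}

In this section and the next one, we fix $0\neq h\in W$ and $b\in\mathbb{R}$, and write $\varphi_q=\varphi_{q,h}$.

\begin{definition}
A semifiltration $F$ is \emph{compatible} if $F(\varphi_q(f))\geq (F(f)-b)/q$ for all homogeneous $f\in R$ and all $q\in\QQ$.
\end{definition}

\begin{lemma}
\label{lem-level}
Let $\nu$ be a multiplicative filtration, and let $v$ and $c$ be as in \eqref{eq-nu}. Then, with $f$ running through homogeneous elements, we have
\begin{equation}
\label{eq-level}
\sup\{\nu(f)-q\,\nu(\varphi_qf)\mid\varphi_qf\neq 0\}=(q-1)A_\omega(v)+cj_q-v(h).
\end{equation}
In particular, if $\nu$ is compatible, then $A_\omega(v)+c/N\leq 0$.
\end{lemma}
\begin{proof}
For $f\in R_{qm+j_q}$ we have
\[
\nu(f)-q\,\nu(\varphi_qf)=v(hf)-q\,v\big(\tau_\omega^e(hf)\big)+cj_q-v(h).
\]
The right hand side does not change if we replace $f$ by $g^qf$. For any $f\in k(X)$ there are $m$ and $0\neq g\in R_m$ such that $g^qf\in R_{qm+j_q}$. So \eqref{eq-level} follows from Lemma~\ref{lem-iterate}. If $\nu$ is compatible, then \eqref{eq-level} is at most $b$. Divide by $q$ and let $q\to\infty$.
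\end{proof}

The main goal of this section is the following statement.

\begin{proposition}
\label{prop-valuation}
For any compatible linearly bounded filtration $F$, there exists a compatible multiplicative filtration $\nu\geq F$.
\end{proposition}

We use two standard operations on seminorms, cf. \cite[Chapter 1]{Be90}. For a semifiltration $G$, put
\[
\widehat G(f)=\lim_{l\to\infty}G(f^l)/l=\sup_{l\geq 1} G(f^l)/l.
\]
If $G=\widehat G$ and $G(g)<\infty$, put
\[
G_g(f)=\lim_{l\to\infty}\big(G(g^lf)-l\,G(g)\big).
\]
The last sequence is non-decreasing. Both $\widehat G$ and $G_g$ are semifiltrations that dominate $G$. We have $\widehat G(f^l)=l\,\widehat G(f)$ and $G_g(gf)=G(g)+G_g(f)$.

\begin{lemma}
\label{lem-operations}
If $G$ is compatible, then so are $\widehat G$ and, when it is defined, $G_g$.
\end{lemma}
\begin{proof}
For $G_g$ this follows from the identity $g^l\varphi_q(f)=\varphi_q(g^{ql}f)$.

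For $\widehat G$, we adapt the conductor argument that lifts a Frobenius splitting to the normalisation, cf. \cite[1.2]{BK05}. Let $f$ be homogeneous, put $y=\varphi_q(f)$, and take a real number $\rho<\widehat G(f)$. For homogeneous $z$, put
\[
I(z)=\inf_{l\geq 0}\big(G(zf^l)-l\rho\big).
\]
Since $G(f^l)\geq l\rho$ for large $l$, we have $I(1)>-\infty$. Also,
\[
I(z)\leq G(z),\qquad I(zz')\geq I(z)+G(z'),\qquad I(zf)\geq I(z)+\rho.
\]
The first two inequalities give $I(z^q)\geq qI(z)$. The identity $f^l\varphi_q(z)=\varphi_q(f^{ql}z)$ gives $I(\varphi_qz)\geq (I(z)-b)/q$. Therefore
\[
I(zy)=I\big(\varphi_q(z^qf)\big)\geq I(z)+(\rho-b)/q.
\]
By induction, $G(y^l)\geq I(y^l)\geq I(1)+l(\rho-b)/q$. Hence $\widehat G(y)\geq(\rho-b)/q$. It remains to let $\rho$ tend to $\widehat G(f)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-valuation}]
Let $\Sigma$ be the set of compatible multiplicative semifiltrations $\nu\geq F$. It is closed in the product of the intervals $[F(f),\infty]$ over all homogeneous $f$, so it is compact. We have to find an element of $\Sigma$ that is finite on non-zero elements. Fix $C_0>0$ such that $|F|\leq C_0m$ on $R_m\setminus\{0\}$.

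\medskip
\textbf{Step 1.} We show that for any homogeneous $g\neq 0$ there is $\nu\in\Sigma$ with $\nu(g)\leq C_0\deg g$. Put $\rho=\widehat F(g)\leq C_0\deg g$. Consider the set of compatible semifiltrations $G\geq F$ such that $G(gf)=\rho+G(f)$ for all $f$. By Lemma \ref{lem-operations}, it contains $(\widehat F)_g$ and is preserved by both of our operations. It also contains the supremum of any non-empty chain in it. By Zorn's lemma, it has a maximal element~$\nu$.

By maximality, $\nu=\widehat\nu$, and $\nu=\nu_z$ whenever $\nu(z)<\infty$. So $\nu(zf)=\nu(z)+\nu(f)$ for such $z$. If $\nu(z)=\infty$, this equality is automatic. Thus $\nu\in\Sigma$ and $\nu(g)=\rho$.

\medskip
\textbf{Step 2.} Let $f_1,f_2,\ldots$ be non-zero homogeneous elements of degrees $d_i>0$. We show that some $\nu\in\Sigma$ is finite on all of them. Assume the contrary, and put $\epsilon_i=2^{-i}/d_i$. The series $\sum\epsilon_i(\nu(f_i)+C_0d_i)$ has non-negative terms that are continuous in $\nu$, and it diverges at every point of $\Sigma$. By compactness, there is $l$ such that
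\[
\sum_{i\leq l}\epsilon_i\big(\nu(f_i)+C_0d_i\big)>2C_0\quad\text{for all }\nu\in\Sigma.
\]
Let $D$ be a common denominator of $\epsilon_1,\ldots,\epsilon_l$, and put $g=\prod_{i\leq l}f_i^{D\epsilon_i}$. Then $\deg g<D$, so $\nu(g)>2C_0D-C_0\deg g>C_0\deg g$ for all $\nu\in\Sigma$. This contradicts Step 1.

\medskip
\textbf{Step 3.} Choose a basis adapted to $F$ in each $R_m$, taking $1$ in $R_0$. Let $k_0\subset k$ be a countable algebraically closed field that contains the structure constants of the multiplication and of all the maps $\varphi_q$ in these bases. Let $R^\circ$ be the $k_0$-span of the bases. It is a countable ring preserved by the $\varphi_q$. By Step 2, some $\nu^\circ\in\Sigma$ is finite on the non-zero homogeneous elements of $R^\circ$.

Choose a basis $\{c_i\}$ of $k$ over $k_0$. For $f_i\in R^\circ_m$, put $\nu(\sum c_if_i)=\min\nu^\circ(f_i)$. This is a filtration on $R$. Its graded ring is $\gr_{\nu^\circ}R^\circ\otimes_{k_0}k$, which is a domain because $k_0$ is algebraically closed. So $\nu$ is multiplicative. Since $F(\sum c_if_i)=\min F(f_i)$, we have $\nu\geq F$. Finally, $\varphi_q(\sum c_if_i)=\sum c_i^{1/q}\varphi_q(f_i)$, so $\nu$ is compatible.
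\end{proof}

\section{Filtrations close to a torus action}
\label{sec-torus}

Let $\nu$ be a multiplicative filtration, and let $v$ and $c$ be as in \eqref{eq-nu}. In this section, we assume that $v$ is of product type, given by $\mathbb{T}$ and $\xi$. Adding a multiple of the degree to the $\xi$-weights, we get an algebra grading
\[
R=\bigoplus_{m\geq 0,\ \lambda\in\mathbb{R}}R_m^\lambda
\]
such that $\nu(f)$ is the lowest weight $\lambda$ that occurs in $f$. Denote the component of this weight by $\ini(f)$. Thus $\gr_\nu R=R$. We call the elements of the spaces $R_m^\lambda$ \emph{bihomogeneous}. Any filtration $F\leq\nu$ gives a homomorphism of bigraded rings $\gr_FR\to\gr_\nu R=R$.

\begin{proposition}
\label{prop-rigid}
Let $F\leq\nu$ be a compatible filtration. Assume that $S(F)=S(\nu)$ and $A_\omega(v)+c/N=0$. Then the image of $\gr_FR\to R$ contains $aR$ for some bihomogeneous $a\neq 0$.
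\end{proposition}
\begin{proof}
For $0\neq x\in R_m^\lambda$, put
\[
\df(x)=\min\{\lambda-F(f)\mid f\in R_m,\ \ini(f)=x\}\geq 0,
\]
and put $\df(0)=0$. The element $x$ lies in the image if and only if $\df(x)=0$. We have $\df(xy)\leq\df(x)+\df(y)$, and $\df(x+y)\leq\max\{\df(x),\df(y)\}$ for $x,y\in R_m^\lambda$.

For $\epsilon>0$, let $E_m^\epsilon\subset R_m$ be the span of the bihomogeneous $x$ with $\df(x)\leq\epsilon m$. Take a basis $f_i$ of $R_m$ adapted to both $F$ and $\nu$. The elements $\ini(f_i)$ form a basis as well, and $\df(\ini f_i)\leq\nu(f_i)-F(f_i)$. Since $S(F)=S(\nu)$, we get
\begin{equation}
\label{eq-density}
\dim R_m/E_m^\epsilon=o(m^n).
\end{equation}

\medskip
\textbf{Step 1.} We show that the Cartier operator contracts $\df$. Let $h_0\in W$ be the component of $h$ of the lowest $\xi$-weight, and put $\psi_q=\varphi_{q,h_0}\neq 0$. By equivariance, there is a number $\mu_q$ such that $\psi_q$ sends elements of weight $\lambda$ to elements of weight $(\lambda-\mu_q)/q$. Moreover, if $\nu(f)=\lambda$, then
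\[
\varphi_q(f)=\psi_q(\ini f)+\big(\text{terms of weight greater than }(\lambda-\mu_q)/q\big).
\]
Hence $\mu_q$ is the supremum in \eqref{eq-level}. Since $c=-NA_\omega(v)$, we get $\mu_q=rA_\omega(v)-v(h)$. This does not depend on $q$, and we denote it by $\mu$.

Let $y$ be bihomogeneous with $\psi_q(y)\neq 0$. If $\ini(f)=y$, then $\ini(\varphi_qf)=\psi_q(y)$. So the compatibility of $F$ gives
\begin{equation}
\label{eq-contract}
\df(\psi_qy)\leq\big(\df(y)+b-\mu\big)/q.
\end{equation}

\medskip
\textbf{Step 2.} Take $a$ and $\epsilon_0$ from Lemma \ref{lem-test}. For bihomogeneous $g$, the ideal $\psi_q(gR)$ is bigraded. So for such $g$ the conclusion of the lemma still holds for $\psi_q$ if we replace $a$ by one of its non-zero bihomogeneous components. We do so. Let $0\neq x\in aR$ be bihomogeneous of degree $m_0$. We claim that $\df(x)=0$.

Fix $\epsilon>0$ and an integer $M>(m_0+1)/\epsilon_0$. Let $x_1,x_2,\ldots$ be a bihomogeneous basis of $R_1$. By \eqref{eq-density}, for large $m$ and $\ell=Mm$ the conditions
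\[
z\in E_m^\epsilon,\qquad zx_\alpha^\ell\in E_{m+\ell}^\epsilon\quad\text{for all }\alpha
\]
define a non-zero subspace of $R_m$, graded by the weight. Fix such $m$, and a bihomogeneous $z\neq 0$ in this subspace. Then $\df(z)$ and all the $\df(zx_\alpha^\ell)$ are at most $2\epsilon\ell$.

A monomial in the $x_\alpha$ of degree at most $i\ell$ is a product of at most $i$ factors $x_\alpha^\ell$ and a monomial from a fixed finite set. So there is a constant $C_1$, independent of $i$, such that
\begin{equation}
\label{eq-good}
\df(z^iy)\leq 2\epsilon i\ell+C_1\quad\text{for all bihomogeneous $y$ with }\deg y\leq i\ell.
\end{equation}

For $q\in\QQ$, put $i=\lceil(qm_0+j_q)/\ell\rceil$. Since $j_q<q$, for large $q$ we have
\[
\deg z^i\leq q(m_0+1)/M+m\leq\epsilon_0q.
\]
Hence $x=\psi_q(z^iy)$ for some bihomogeneous $y$ with $\deg y\leq qm_0+j_q\leq i\ell$. By \eqref{eq-contract} and \eqref{eq-good},
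\[
\df(x)\leq\frac{2\epsilon\big(q(m_0+1)+\ell\big)+C_1+b-\mu}{q}.
\]
Letting $q\to\infty$, we get $\df(x)\leq 2\epsilon(m_0+1)$. As $\epsilon$ is arbitrary, $\df(x)=0$.
\end{proof}

\section{Two degenerations of a log Fano pair}
\label{sec-two}

Let $O=\oo_{C,0}$ be the local ring of a smooth curve over $k$, with a uniformiser $t$. A \emph{family of log Fano pairs} is a pair $(\XX,\DD)$ with the following properties:
\begin{itemize}
\item $\XX$ is normal, flat and projective over $O$, and its special fiber $X$ is a normal variety;
\item $\DD$ is an effective $\mathbb{Q}$-divisor that does not contain $X$;
\item $-K_\XX-\DD$ is $\mathbb{Q}$-Cartier and ample, and $(X,\Delta)$ is a log Fano pair for $\Delta=\DD|_X$.
\end{itemize}
Note that $\XX$ is regular along the smooth locus of $X$, so divisors can be restricted to~$X$.

In this section, $(\XX,\DD)$ and $(\XX',\DD')$ are two families with identified generic fibers and K-semistable special fibers $(X,\Delta)$ and $(X',\Delta')$. Objects attached to the second family are marked with a prime.

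\subsection{Filtrations}
Put $u=\ord_X$ and $u'=\ord_{X'}$. By weak approximation, there is a rational $(n+1)$-form $\Omega$ over $k$ on $\XX$ that has simple poles along both $X$ and $X'$. Let $\omega$ and $\omega'$ be its residues. For sufficiently divisible $N$, put
\[
\mathcal{L}=-N(\dv\Omega+X+\DD),\qquad \Lambda_m=\mathrm{H}^0(\XX,m\mathcal{L})\subset k(\XX).
\]
The divisor $\mathcal{L}$ does not contain $X$, and it restricts to $L=-N(\dv\omega+\Delta)$. By Serre vanishing, we may assume that $\Lambda_m/t\Lambda_m=R_m$ for all $m$, with $R$ as in section \ref{subsec-ring}. The same applies to $\XX'$.

The $O$-modules $\Lambda_m$ and $\Lambda'_m$ are lattices in the space $V_m$ of sections of $m\mathcal{L}$ on the generic fiber. They are given by $u\geq 0$ and $u'\geq 0$, respectively. Following \cite{BX19}, define filtrations on $R$ and $R'$ by
\[
F(f)=\max\{u'(\tilde f)\mid\tilde f\in\Lambda_m\text{ lifts }f\},\qquad
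F'(f)=\max\{u(\tilde f)\mid\tilde f\in\Lambda'_m\text{ lifts }f\}
\]
for $f\neq 0$. Choose a basis $e_i$ of $\Lambda_m$ and integers $\lambda_i$ such that $t^{-\lambda_i}e_i$ is a basis of $\Lambda'_m$. These bases reduce to adapted bases of $R_m$ and $R'_m$, on which $F$ and $F'$ take the values $\lambda_i$ and $-\lambda_i$. Thus
\begin{equation}
\label{eq-opposite}
S_m(F)+S_m(F')=0.
\end{equation}
Since $R$ and $R'$ are generated in degree $1$, both $\lambda_i$ and $-\lambda_i$ are bounded below linearly in $m$. So $F$ and $F'$ are linearly bounded.

\begin{lemma}
\label{lem-compatible}
The filtration $F$ is compatible for suitable $r$, $h$ and $b$. The same holds for $F'$.
\end{lemma}
\begin{proof}
Choose $r$ as in section \ref{subsec-ring}, so large that there is a function $\tilde h\neq 0$ with $\dv\tilde h\geq r(\dv\Omega+\DD)$ on the generic fiber. Multiplying it by a power of $t$, we may assume that $u(\tilde h)=0$. Then $h=\tilde h|_X$ is a non-zero element of $W$. Put $b=-u'(\tilde h)$.

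Let $\tilde f\in\Lambda_{qm+j_q}$ be a lift of $f\neq 0$ with $u'(\tilde f)=F(f)$, and put $\tilde y=\tau_\Omega^e(\tilde h\tilde f)$. As in \eqref{eq-phi}, we have $\tilde y\in V_m$. By Lemma \ref{lem-residue} applied to $X$, the function $\tilde y$ lies in $\Lambda_m$ and lifts $\varphi_{q,h}(f)$. By the same lemma applied to $X'$, we have $u'(\tilde y)\geq(F(f)-b)/q$.
\end{proof}

By Proposition \ref{prop-valuation}, there are compatible multiplicative filtrations $\nu\geq F$ and $\nu'\geq F'$. Define $v,c$ and $v',c'$ by \eqref{eq-nu}.

\begin{proposition}
\label{prop-equalities}
We have $\beta_{(X,\Delta)}(v)=0$ and $A_\omega(v)+c/N=S(\nu)=S(F)=0$. The same holds for the second family.
\end{proposition}
\begin{proof}
By Lemma \ref{lem-level} and K-semistability,
\[
0\geq A_\omega(v)+c/N\geq S(v)+c/N=S(\nu)\geq S(F).
\]
There is a similar chain for $F'$. Since $S(F)+S(F')=0$ by \eqref{eq-opposite}, all these inequalities are equalities.
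\end{proof}

\subsection{K-polystable fibers}
In the rest of this section, we assume that both special fibers are K-polystable. Then $v$ and $v'$ are of product type. So $R$ and $R'$ are bigraded as in section \ref{sec-torus}.

\begin{proposition}
\label{prop-exact}
We have $F=\nu$ and $F'=\nu'$.
\end{proposition}
\begin{proof}
The part of $\gr_FR$ of degree $m$ and weight $j$ is
\[
\frac{\Lambda_m\cap t^j\Lambda'_m}{(\Lambda_m\cap t^{j+1}\Lambda'_m)+(t\Lambda_m\cap t^j\Lambda'_m)}.
\]
Multiplication by $t^{-j}$ identifies it with the part of $\gr_{F'}R'$ of degree $m$ and weight $-j$. So the two graded rings are one ring $B$, and $\dim B_m=\dim R_m=\dim R'_m$. By Propositions \ref{prop-rigid} and \ref{prop-equalities}, we have homomorphisms $\alpha\colon B\to R$ and $\alpha'\colon B\to R'$ whose images contain non-zero ideals $aR$ and $a'R'$. In particular, their kernels have dimension $o(m^n)$ in degree $m$.

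Suppose that a homogeneous element $x$ lies in $\ker\alpha$, but not in $\ker\alpha'$. Then $xB_m\subset\ker\alpha$ has dimension at least $\dim\alpha'(B_m)$, which is impossible for large $m$. By symmetry, $\ker\alpha=\ker\alpha'$. So $\bar B=B/\ker\alpha$ is a common subring of $R$ and $R'$, and the three rings have the same fraction field.

For $x\in R$ we have $ax^l\in\bar B\subset R'$ for all $l\geq 0$. As $R'$ is Noetherian and normal, $x\in R'$. By symmetry, $R=R'$. Since $a$ is bihomogeneous, this identification preserves degrees and reverses weights. Therefore
\[
S_m(\nu)+S_m(\nu')=0=S_m(F)+S_m(F')
\]
for every $m\geq 1$. Since $F\leq\nu$ and $F'\leq\nu'$, we conclude by taking common adapted bases.
\end{proof}

As in \cite{AHH23, ABHX20}, consider the regular surface
\[
Z=\Spec O[s,s']/(ss'-t),\qquad o=\{s=s'=0\},
\]
and the graded $\oo_Z$-algebra $\BB$ with components
\[
\BB_m=\bigoplus_{j\in\mathbb{Z}}(\Lambda_m\cap t^j\Lambda'_m)\,s'^{-j}\subset V_m[s'^{\pm 1}].
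\]
The module $\BB_m$ is free with the basis $s'^{-\lambda_i}e_i$. Over $\{s'\neq 0\}$ it is the pullback of $\Lambda_m$, and over $\{s\neq 0\}$ it is the pullback of $\Lambda'_m$. The fiber of $\BB$ at $o$ is $\gr_FR$, which is isomorphic to $R$ by Proposition \ref{prop-exact}. By Nakayama's lemma, $\BB$ is generated by $\BB_1$.

Thus $\YY=\Proj\BB$ is flat and projective over $Z$. Over $\{s'\neq 0\}$ and $\{s\neq 0\}$ it is equal to $\XX\times\mathbb{G}_m$ and $\XX'\times\mathbb{G}_m$, respectively. Let $Y\subset\YY$ be the fiber over $o$, and let $\EE$ be the closure of $\DD\times\mathbb{G}_m$. Put $\TT=\{s=0\}\subset\YY$ and $\TT'=\{s'=0\}\subset\YY$.

\begin{proposition}
\label{prop-family}
The support of $\EE$ does not contain $Y$. There are isomorphisms of polarised families
\[
(\TT,\EE|_\TT)\simeq(X,\Delta)\times\mathbb{A}^1,\qquad(\TT',\EE|_{\TT'})\simeq(X',\Delta')\times\mathbb{A}^1.
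\]
\end{proposition}
\begin{proof}
The algebra $\BB/s\BB$ is the Rees algebra of $F=\nu$. This filtration comes from a grading of $R$, for which the ideals of the components of $\Delta$ are homogeneous. So $\TT\simeq X\times\mathbb{A}^1$, and the closure of $\Delta\times\mathbb{G}_m$ corresponds to $\Delta\times\mathbb{A}^1$. The same applies to $\TT'$. Hence it is enough to prove the first claim.

Note that $\YY$ is regular along the smooth locus of $Y$. Put
\[
\widetilde\Omega=\frac{ds'}{s'}\wedge\Omega=-\frac{ds}{s}\wedge\Omega,\qquad
\widetilde{\mathcal{L}}=-N(\dv\widetilde\Omega+\TT+\TT'+\EE).
\]
On the two charts of $\YY\setminus Y$, the divisor $\widetilde{\mathcal{L}}$ is the pullback of $\mathcal{L}$ and of $\mathcal{L}'$. So the rational functions in $\BB_1$ generate $\oo(\widetilde{\mathcal{L}})$ outside $Y$. Take an element $z=s'^{-\lambda_1}e_1$ of our basis of $\BB_1$, and put $f=e_1|_X\in R_1$. Since $z$ is non-zero in the fiber of $\BB$ at $o$, and $Y$ has codimension $2$, near the generic point of $Y$ we have $\dv z=-\widetilde{\mathcal{L}}$.

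We restrict this equality to $\TT$ and compare the coefficients of $Y$. The valuation $\ord_Y$ of $k(\TT)=k(X)(s')$ extends $v$, and $\ord_Y(s')=1$. Up to sign, the residue of $\widetilde\Omega$ along $\TT$ is $\tilde\omega=\frac{ds'}{s'}\wedge\omega$. Let $\gamma\geq 0$ be the coefficient of $Y$ in $\EE|_\TT$. Using Proposition \ref{prop-equalities}, we get
\[
N(\ord_Y\tilde\omega+1+\gamma)=v(f)-\nu(f)=-c=NA_\omega(v).
\]
The map $\tau_{\tilde\omega}$ restricts to $\tau_\omega$ on $k(X)$. So by \eqref{eq-divisorial} we have
\[
\ord_Y\tilde\omega+1=A_{\tilde\omega}(\ord_Y)\geq A_\omega(v).
\]
Hence $\gamma=0$, which means that $Y$ is not contained in the support of $\EE$.
\end{proof}

\section{Proof of main theorems}
\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{main-thm2}]
We use the notation of section \ref{sec-two}. Assume that $(X,\Delta)$ is K-stable. By Proposition \ref{prop-equalities}, the valuation $v$ is trivial and $c=0$. So $F\leq 0$ on non-zero elements, all the $\lambda_i$ are non-positive, and $F'\geq 0$.

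Suppose that $F'(f)>0$ for some $0\neq f\in R'_l$. Then $F'\geq i$ on the subspace $f^iR'_{il}\subset R'_{2il}$, whose relative dimension tends to $2^{-n}$ as $i\to\infty$. This gives $S(F')>0$, which contradicts Proposition \ref{prop-equalities}. Thus all the $\lambda_i$ vanish, and $\Lambda_m=\Lambda'_m$ for all $m$. So the isomorphism of the generic fibers extends to $\XX\simeq\XX'$. It identifies $\DD$ with $\DD'$, because they have no vertical components.

If both special fibers are K-polystable, then Proposition \ref{prop-family} gives
\[
(X,\Delta)\simeq(Y,\EE|_Y)\simeq(X',\Delta').\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Put $O=k[t]_{(t)}$. We take two copies of the constant family $(X,\Delta)\times\Spec O$, and identify their generic fibers by an automorphism defined over $k(t)$.

The group $\Aut(X,\Delta)$ is linear algebraic. If it is infinite, then it contains $\mathbb{G}_a$ or $\mathbb{G}_m$, so it has a $k(t)$-point that is not an $O$-point. By Theorem \ref{main-thm2}, this is impossible for a K-stable pair.

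Now assume that $(X,\Delta)$ is K-polystable. Fix a basis of $R_1$, and write $\GL=\GL(R_1)$. The columns of a matrix in $\GL$ form a basis of $R_1$, so they embed $X$ into a fixed projective space $\mathbb{P}$. Taking the Hilbert point of $X$ and the Chow form of the cycle $N\Delta$ (omitted if $\Delta=0$), we get a morphism
\[
\pi\colon\GL\to\mathbb{H}=\operatorname{Hilb}(\mathbb{P})\times\mathbb{P}',
\]
where $\mathbb{P}'$ is a complete linear system on $(\mathbb{P}^\vee)^n$. This is an orbit map for the right action of $\GL$ on $\mathbb{H}$. Its image is a reduced locally closed subscheme isomorphic to $G\backslash\GL$, where $G$ is the stabiliser group scheme. The group $G_{\mathrm{red}}$ is an extension of $\Aut(X,\Delta)$ by the scalars. So it is enough to show that the unipotent radical $U$ of $G_{\mathrm{red}}$ is trivial.

The scheme $U\backslash G$ is affine, because its reduction $U\backslash G_{\mathrm{red}}$ is an affine group. By faithfully flat descent, the morphism
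\begin{equation}
\label{eq-affine}
U\backslash\GL\to G\backslash\GL
\end{equation}
is affine.

Suppose that $U\neq 1$, and take $g\in U(k(t))\setminus U(O)$. Use it to identify the generic fibers. Then we may write $\Lambda_m=R_m\otimes O$ and $\Lambda'_m=t^{lm}g(\Lambda_m)$ for some $l\in\mathbb{Z}$. Replacing $\Lambda'_m$ by $t^{-lm}\Lambda'_m$ does not change the algebra $\BB$ up to isomorphism, so we may assume that $l=0$. By the theory of elementary divisors,
\[
g=P\,t^{-\lambda}P',\qquad P,P'\in\GL(O),
\]
where $t^\lambda$ is the diagonal matrix with entries $t^{\lambda_i}$. Consider the morphisms
\[
M=P\,s'^{-\lambda}\colon\{s'\neq 0\}\to\GL,\qquad M'=P'^{-1}s^{\lambda}\colon\{s\neq 0\}\to\GL.
\]
On the intersection of these open subsets of $Z$ we have $M=gM'$. So they glue to a morphism $\sigma\colon Z\setminus\{o\}\to U\backslash\GL$. It is equivariant for $z\in\mathbb{G}_m$ acting on $Z$ by $(s,s')\mapsto(zs,z^{-1}s')$, and on $U\backslash\GL$ by right multiplication by $z^\lambda$.

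We claim that the composition of $\sigma$ with \eqref{eq-affine} extends to $Z$. The columns of $M$ form a basis of $\BB_1$, which embeds the flat family $\YY$ into $\mathbb{P}\times Z$. This extends the map to the Hilbert scheme. The Chow forms over $Z\setminus\{o\}$ define a divisor, whose closure in the regular scheme $Z\times(\mathbb{P}^\vee)^n$ is Cartier. By Proposition \ref{prop-family}, the support of $\EE$ meets $Y$ in dimension at most $n-1$. So this closure does not contain the fiber over $o$, and it extends the map to $\mathbb{P}'$. We get a morphism $Z\to\mathbb{H}$. By Proposition~\ref{prop-family} again, the family of pairs over the line $\{s=0\}$ is a product, so the image of $o$ lies in the orbit $G\backslash\GL$. Since $Z$ is reduced, the morphism factors through this orbit, and the claim follows.

As \eqref{eq-affine} is affine, $Z$ is normal, and $o$ has codimension $2$, the morphism $\sigma$ also extends to $Z$. The extension is equivariant, so $\sigma(o)$ is fixed by all the $z^\lambda$. The stabiliser of $\sigma(o)$ is conjugate to the unipotent group $U$. Hence $\lambda=0$, and $g\in\GL(O)\cap U(k(t))=U(O)$. This contradiction proves the theorem.
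\end{proof}

\begin{thebibliography}{ABHX20}

\bibitem[ABHX20]{ABHX20}
J. Alper, H. Blum, D. Halpern-Leistner, C. Xu.
\newblock {\em Reductivity of the automorphism group of K-polystable Fano varieties.}
\newblock Invent. Math. 222, 995--1032 (2020).

\bibitem[AHH23]{AHH23}
J. Alper, D. Halpern-Leistner, J. Heinloth.
\newblock {\em Existence of moduli spaces for algebraic stacks.}
\newblock Invent. Math. 234, 949--1038 (2023).

\bibitem[Be90]{Be90}
V. Berkovich.
\newblock {\em Spectral theory and analytic geometry over non-Archimedean fields.}
\newblock Math. Surveys and Monographs 33, Amer. Math. Soc., 1990.

\bibitem[BJ20]{BJ20}
H. Blum, M. Jonsson.
\newblock {\em Thresholds, valuations, and K-stability.}
\newblock Adv. Math. 365, 107062 (2020).

\bibitem[BX19]{BX19}
H. Blum, C. Xu.
\newblock {\em Uniqueness of K-polystable degenerations of Fano varieties.}
\newblock Ann. of Math. 190, 609--656 (2019).

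\bibitem[BC11]{BC11}
S. Boucksom, H. Chen.
\newblock {\em Okounkov bodies of filtered linear series.}
\newblock Compos. Math. 147, 1205--1229 (2011).

\bibitem[BK05]{BK05}
M. Brion, S. Kumar.
\newblock {\em Frobenius splitting methods in geometry and representation theory.}
\newblock Progress in Mathematics 231, Birkh\"auser, 2005.

\bibitem[Ca20]{Ca20}
E. Canton.
\newblock {\em Berkovich log discrepancies in positive characteristic.}
\newblock Pure Appl. Math. Q. 16 (2020).

\bibitem[Fu19]{Fu19}
K. Fujita.
\newblock {\em A valuative criterion for uniform K-stability of $\mathbb{Q}$-Fano varieties.}
\newblock J. Reine Angew. Math. 751, 309--338 (2019).

\bibitem[HH90]{HH90}
M. Hochster, C. Huneke.
\newblock {\em Tight closure, invariant theory, and the Brian\c{c}on--Skoda theorem.}
\newblock J. Amer. Math. Soc. 3, 31--116 (1990).

\bibitem[JM12]{JM12}
M. Jonsson, M. Musta\c{t}\u{a}.
\newblock {\em Valuations and asymptotic invariants for sequences of ideals.}
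\newblock Ann. Inst. Fourier 62, 2145--2209 (2012).

\bibitem[Li17]{Li17}
C. Li.
\newblock {\em K-semistability is equivariant volume minimization.}
\newblock Duke Math. J. 166, 3147--3218 (2017).

\bibitem[LXZ22]{LXZ22}
Y. Liu, C. Xu, Z. Zhuang.
\newblock {\em Finite generation for valuations computing stability thresholds and applications to K-stability.}
\newblock Ann. of Math. 196, 507--566 (2022).

\bibitem[Ma57]{Ma57}
Y. Matsushima.
\newblock {\em Sur la structure du groupe d'hom\'eomorphismes analytiques d'une certaine vari\'et\'e k\"ahl\'erienne.}
\newblock Nagoya Math. J. 11, 145--150 (1957).

\bibitem[Sch09]{Sch09}
K. Schwede.
\newblock {\em $F$-adjunction.}
\newblock Algebra Number Theory 3, 907--950 (2009).

\bibitem[XZ26]{XZ26}
C. Xu, Z. Zhuang.
\newblock {\em Open problems in K-stability of Fano varieties.}
\newblock arXiv:2601.15576, 2026.

\end{thebibliography}
\end{document}
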